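\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{thm}{Theorem}
\newtheorem{question}{Question}
\newtheorem*{thm*}{Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\gr}{\operatorname{graph}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\id}{\mathrm{Id}}

\begin{document}

\title{Periodic points of H\"older Hamiltonian homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Conley conjecture for H\"older Hamiltonian homeomorphisms of closed symplectically aspherical manifolds of any dimension. A Hamiltonian homeomorphism which is Lipschitz, or only bi-H\"older with exponent greater than $(3-\sqrt5)/2\approx 0.382$, has infinitely many periodic points. In the same range we prove the cup-length Arnold conjecture, which is known to fail for general Hamiltonian homeomorphisms. No bound is assumed on the approximating diffeomorphisms. The range extends below the exponent $1/2$, where actions can no longer be defined by integration. We recover them from a first order expansion, in the spectral distance, of the Liouville flow along the graph.
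\end{abstract}

\section{Introduction}

A landmark of Hamiltonian dynamics is the solution of the Conley conjecture. After the non-degenerate case \cite{SZ} and the case of surfaces \cite{FH}, it was obtained by Hingston for tori \cite{Hi}, and by Ginzburg \cite{Gi} in the following form:

\begin{thm*}
If a Hamiltonian diffeomorphism of a closed symplectically aspherical manifold has finitely many fixed points, then it has periodic points of arbitrarily large minimal period.
\end{thm*}

The conclusion is topological, so it makes sense for \emph{Hamiltonian homeomorphisms}, that is, homeomorphisms which are uniform limits of Hamiltonian diffeomorphisms. On surfaces of positive genus, Le Calvez proved the conjecture in this class \cite{LC}, by methods specific to dimension two. In higher dimension, the proofs of Hingston and Ginzburg rest on the actions of periodic orbits and on the linearized flow along them. Neither is available for a homeomorphism. One may hope that a little regularity is enough to replace them.

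\begin{question}[Conley conjecture]\label{q:conley}
Does a Lipschitz, or H\"older, Hamiltonian homeomorphism of a closed symplectically aspherical manifold have infinitely many periodic points?
\end{question}

There is a parallel question for fixed points. Let $\cl(M)$ be the largest $m$ such that some product of $m-1$ classes of positive degree in $H^*(M;\Z/2)$ is non-zero. In the aspherical case, a Hamiltonian diffeomorphism has at least $\cl(M)$ fixed points \cite{Fl,Ho}.

\begin{question}[Arnold conjecture]\label{q:arnold}
Does this bound hold for Lipschitz, or H\"older, Hamiltonian homeomorphisms?
\end{question}

The closest earlier results are those of Buhovsky, Humili\`ere and Seyfaddini. The first one shows that some regularity is needed in question \ref{q:arnold}.

\begin{thm*}[\cite{BHS1} for (a); \cite{BHS2} for (b) and (c), together with \cite{KS} for barcodes]
Let $M$ be a closed connected symplectic manifold.
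\begin{itemize}
\item[(a)] If $\dim M\geq4$, some Hamiltonian homeomorphism of $M$ has exactly one fixed point.
\item[(b)] If $M$ is symplectically aspherical, spectral invariants and barcodes, taken up to a common shift, are $C^0$-continuous and extend continuously to Hamiltonian homeomorphisms.
\item[(c)] In that case, a Hamiltonian homeomorphism with finitely many fixed points has at least $\cl(M)$ distinct spectral invariants.
\end{itemize}
\end{thm*}

In the example (a), one fixed point therefore accounts for several spectral invariants, and has no well-defined action. This is the phenomenon that we have to exclude, for a map and its iterates.

\subsection{Main results}

Given $\alpha,\beta\in[0,1]$, we call a homeomorphism $\phi$ \emph{$(\alpha,\beta)$-H\"older} if $\phi$ is $\alpha$-H\"older and $\phi^{-1}$ is $\beta$-H\"older. The exponent $0$ imposes no condition. Our hypothesis will be
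\begin{equation}\label{eq:H}
(1-\alpha)(1-\beta)<\max(\alpha,\beta).\tag{H}
\end{equation}
It holds if one of the exponents exceeds $1/2$, and in particular if $\phi$ is Lipschitz. For $\alpha=\beta$ it reads $\alpha>(3-\sqrt5)/2$.

\begin{thm}\label{thm:conley}
Let $M$ be a closed connected symplectically aspherical manifold of positive dimension, and let $\phi$ be an $(\alpha,\beta)$-H\"older Hamiltonian homeomorphism of $M$, where \eqref{eq:H} holds. If $\phi$ has finitely many fixed points, then it has a periodic point of minimal period $k$ for every sufficiently large prime $k$. In particular, $\phi$ always has infinitely many periodic points.
\end{thm}

\begin{thm}\label{thm:arnold}
For $M$ and $\phi$ as in theorem \ref{thm:conley}, $\phi$ has at least $\cl(M)$ fixed points.
\end{thm}

The hypothesis concerns $\phi$ alone. The approximating diffeomorphisms need not be bounded in any H\"older norm, and $\phi$ need not come from a continuous Hamiltonian. Both theorems follow from the existence of actions for the fixed points. Since $\phi$ can be replaced by $\phi^{-1}$, it suffices to consider $\alpha\leq\beta$. Below, $c(a,H)$ is the spectral invariant of $H$ associated with a class $a\in H_*(M)\setminus\{0\}$, and $H^{\#k}$ generates the $k$-th iterate.

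\begin{thm}\label{thm:action}
Let $M$ and $\phi$ be as in theorem \ref{thm:conley}, with $\alpha\leq\beta$ and $\Fix\phi$ finite. There are Hamiltonians $H_i$ whose time-$1$ maps converge to $\phi$, and a continuous function $S:M\to\R$, with the following property. If $k=1$, or if $k$ is a sufficiently large prime with $\Fix\phi^k=\Fix\phi$, then for every $a\neq0$,
$$
\lim_{i\to\infty}c(a,H_i^{\#k})\in\{kS(p)\;|\;p\in\Fix\phi\}.
$$
\end{thm}

For a diffeomorphism, $S$ is a primitive of a Liouville form along the graph. Above the exponent $1/2$, Young's integral provides a candidate for such a primitive, although its relation to spectral invariants is not clear. Below $1/2$ the integral is undefined. We use instead the fact that the primitive is the Hamiltonian which moves the graph along the Liouville flow. We show that the time-$\delta$ Liouville flow acts on the graph like a small Hamiltonian flow, up to an error $\delta^{1+\eps}$ in the spectral distance (theorem \ref{thm:first-order}). The function $S$ is the derivative at $\delta=0$. The H\"older exponents of the iterates, which deteriorate with $k$, play no role.

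\subsection{Further questions}

We do not claim that \eqref{eq:H} is optimal, and our arguments say nothing about the periodic points of general Hamiltonian homeomorphisms.

\begin{question}
Do theorems \ref{thm:conley} and \ref{thm:arnold} hold for $\alpha=\beta>1/3$?
\end{question}

The value $1/3$ comes from the twist generated in a Darboux ball by $h(|z|^2)$, where $h(s)=\sin\log s$ near $0$. It is bi-H\"older with exponent $1/3$, and the primitive $h(s)-sh'(s)$ of the radial Liouville form along its graph has no limit at the origin.

\subsection{Organization of the paper}

In section \ref{sec:periodic} we deduce theorems \ref{thm:conley} and \ref{thm:arnold} from theorem \ref{thm:action}. In section \ref{sec:action} we state the first order expansion and use it to prove theorem \ref{thm:action}. The expansion is established in section \ref{sec:liouville}, which is where \eqref{eq:H} enters. Appendix \ref{sec:app} contains two lemmata on generating functions.

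\subsection{Notations and conventions}\label{sec:notation}

From now on $(M^{2n},\om)$ is closed and connected, and $\om$ and $c_1$ vanish on $\pi_2(M)$. Homology has coefficients in $\Z/2$, and $\|\cdot\|$ is the uniform norm.

\medskip\noindent$\bullet$ {\bf Spectral invariants.}
We put $\iota_{X_H}\om=-dH$. The action of a contractible orbit is $\int H\,dt$ minus the area of a capping disc. The Hamiltonian $H\#G$ generates the flow of $G$ followed by that of $H$. We write $c(H)=c([M],H)$ and use the following properties \cite{Sc}.
\begin{itemize}
\item[(S1)] $c(a,H)$ lies in the action spectrum of $H$, which has measure zero.
\item[(S2)] $\int\min(H_t-G_t)\,dt\leq c(a,H)-c(a,G)\leq\int\max(H_t-G_t)\,dt$.
\item[(S3)] $c(H)$ depends only on the mean of $H$ and on the homotopy class of its flow with fixed ends. It is invariant under conjugation, and $c(H\#G)\leq c(H)+c(G)$.
\item[(S4)] $c$ is bounded on the Hamiltonians supported in a given displaceable compact set.
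\end{itemize}

\noindent$\bullet$ {\bf Branes.}
A \emph{Liouville form} is a $1$-form $\lambda$ such that $-d\lambda$ is the symplectic form. Its Liouville field is defined by $\iota_{Y_\lambda}d\lambda=\lambda$. The flow of $Y_\lambda$ multiplies $\lambda$ by $e^s$, and $Y_{\lambda-dK}=Y_\lambda-X_K$.

A \emph{brane} is a closed Lagrangian submanifold $L$ with a primitive $f$ of $\lambda_{|L}$. We identify the $\lambda$-brane $(L,f)$ with the $(\lambda-dK)$-brane $(L,f-K)$. An isotopy of branes $L_s$ is given by embeddings $j_s$ and functions $f_s$ with $df_s=j_s^*\lambda$. Its \emph{Hamiltonian} is the function
$$
G_s=\partial_sf_s-\lambda(\partial_sj_s)
$$
on $L_s$. It is unchanged by reparametrization and by the above identification. The flow of any extension of $G_s$ takes $L_0$ to $L_s$. Conversely, the flow of $H$ acts on branes by the rule $G_s=H_{s|L_s}$.

The Liouville flow acts on branes by $f_s=e^sf_0$, so that $G_s=f_s$. Applying its time-$s$ map to an isotopy multiplies the Hamiltonian of that isotopy by $e^s$.

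\medskip\noindent$\bullet$ {\bf Functions quadratic at infinity.}
Let $B$ be a closed manifold or a point. A smooth function $F:B\times\R^m\to\R$ is \emph{quadratic at infinity} if $F-Q$ has bounded differential, for some non-degenerate quadratic form $Q$ on $\R^m$. Put $H^t(F)=H_*(\{F<t\},\{F<-T\})$, with $T\gg0$, and
\begin{align*}
c_-(F)&=\inf\{t\;|\;H^t(F)\to H^\infty(F)\text{ is non-zero}\},\\
c_+(F)&=\inf\{t\;|\;H^t(F)\to H^\infty(F)\text{ is onto}\}.
\end{align*}
If $B$ is a point, these numbers agree and are denoted by $\sigma(F)$. The \emph{boundary depth} $b(F)$ (see \cite{Us}) is the infimum of the $b\geq0$ such that, for all $t$, any class of $H^t(F)$ which vanishes in $H^\infty(F)$ already vanishes in $H^{t+b}(F)$. Duality and the K\"unneth formula give
$$
c_+(F)=-c_-(-F),\qquad b(-F)=b(F),\qquad b(F\oplus F')\geq b(F).
$$
If $F$ has only one critical point, then $b(F)=0$. We write $F_w=F(w,\cdot)$.

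\medskip\noindent$\bullet$ {\bf Generating functions.}
We recall some facts from \cite{Si,Vi1,Th}. Endow $T^*B$ with its canonical Liouville form, and let $O$ be the zero section with primitive $0$. A brane $(L,f)$ isotopic to $O$ has a generating function $F$ which equals $f$ on the fibrewise critical set, and such that $F-Q$ is constant outside a compact set. It is unique up to stabilization and fibrewise diffeomorphism, so $\sigma(F_w)$ and $b(F_w)$ depend only on the brane and on $w$. Along an isotopy one can choose $F_s$ smoothly in $s$, and then $\partial_sF_s=G_s$ on the fibrewise critical set.

The \emph{spectral distance} between two such branes is
$$
d_\gamma(L,L')=\max\big(c_+(F\ominus F'),-c_-(F\ominus F')\big),
$$
where $F\ominus F'=F(w,\xi)-F'(w,\xi')$. It satisfies the triangle inequality, it is invariant under Hamiltonian flows, and $d_\gamma(\gr dg,\gr dg')=\|g-g'\|$. The numbers $c_\pm$ are additive for products of branes.

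\section{Fixed and periodic points}\label{sec:periodic}

\noindent{\it Proof of theorem \ref{thm:arnold}:}
We may assume that $\alpha\leq\beta$ and that $\Fix\phi$ is finite. Up to a shift, the spectral invariants of $\phi$ are the numbers $\lim_ic(a,H_i)$. By statement (c) of the introduction, they take at least $\cl(M)$ values. By theorem \ref{thm:action}, they lie in $S(\Fix\phi)$.\qed

\medskip

For theorem \ref{thm:conley} we need a strict form of subadditivity under iteration. In the smooth case, Ginzburg and G\"urel \cite{GG} draw an inequality of this kind from the theory of symplectically degenerate maxima. We obtain it from (S4), by a variant of the displacement arguments of \cite{Vi1,Sc,EP}.

\begin{lemma}\label{le:strict}
Let $G_i$ be Hamiltonians whose time-$1$ maps converge uniformly to a homeomorphism $\psi$ with finitely many fixed points. There are $\eta,C>0$ such that, for all large $i$ and all $m\geq1$,
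$$
c(G_i^{\#m})\leq m\big(c(G_i)-\eta\big)+C.
$$
\end{lemma}

\noindent{\it Proof:}
Choose a smooth function $u$ with displaceable support, equal to $1$ near $\Fix\psi$. Outside any neighbourhood of $\Fix\psi$, the map $\psi$ moves all points by a definite amount. Hence there is $\eta>0$ such that, for $s\in[0,\eta]$ and $i$ large, the time-$1$ maps of $(-su)\#G_i$ and $G_i$ have the same fixed points. The actions for the former are those for the latter minus $s$. By (S1) and (S2), the Hamiltonian $G_i'=(-\eta u)\#G_i$ satisfies $c(G_i')=c(G_i)-\eta$.

Let $A$ and $B$ be the flows of $\eta u$ and $G_i'$. The flow of $G_i^{\#m}$ is homotopic to
$$
(AB)^m=A^m\,(A^{1-m}BA^{m-1})\cdots(A^{-1}BA)\,B,
$$
and the means of the corresponding Hamiltonians agree. By (S3), $c(G_i^{\#m})\leq c(m\eta u)+m\,c(G_i')$. The first term is bounded by (S4).\qed

\medskip

\noindent{\it Proof of theorem \ref{thm:conley}:}
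We may assume that $\alpha\leq\beta$. Suppose that $\Fix\phi$ is finite and that $\Fix\phi^k=\Fix\phi$ for infinitely many primes $k$. By theorem \ref{thm:action}, there are a fixed point $p$ and an infinite set $P$ of such primes with $\lim_ic(H_i^{\#k})=kS(p)$ for all $k\in P$.

Fix $k\in P$ and apply lemma \ref{le:strict} to $G_i=H_i^{\#k}$. Write a larger $l\in P$ as $l=mk+r$ with $0\leq r<k$. Subadditivity gives
$$
lS(p)\leq m\big(kS(p)-\eta\big)+C+r\lim_ic(H_i).
$$
Dividing by $l$ and letting $l\to\infty$, we get $S(p)\leq S(p)-\eta/k$, a contradiction.\qed

\section{The action of a fixed point}\label{sec:action}

Let $\phi$ be as in theorem \ref{thm:action}. Choose Hamiltonians $H_i$ whose time-$1$ maps $\phi_i$ converge to $\phi$. We may assume that all iterates of $\phi_i$ are non-degenerate, and that $c(H_i)=0$. Then $c(a,H_i^{\#k})\in[-k\gamma(\phi_i),0]$, where the spectral norms $\gamma(\phi_i)$ are bounded by statement (b) of the introduction. After extracting a subsequence, $c(a,H_i^{\#k})$ converges for all $a$ and $k$.

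\subsection{A Liouville form near the graph}\label{sec:form}

Let $N=M\times M$, with points $(x,y)$, form $\Omega=(-\om)\oplus\om$ and diagonal $\Delta$. Denote by $\Gamma$ and $\Gamma_i$ the graphs of $\phi$ and $\phi_i$. The covering
$$
\widehat N=(\widetilde M\times\widetilde M)/\pi_1(M)
$$
of $N$ contains a copy of $\Delta$ which carries its fundamental group. By the relative Hurewicz theorem, the integral group $H_2(\widehat N,\Delta)$ is generated by spheres, so $\Omega$ vanishes on it. Hence $\widehat N$ has a Liouville form $\lambda$ with $\lambda_{|\Delta}=0$. Adding the differential of a function which vanishes on $\Delta$, we arrange that
\begin{equation}\label{eq:radial}
\lambda=\lambda_p(y)-\lambda_p(x)\quad\text{near }(p,p)\in\Delta,\text{ for each }p\in\Fix\phi,
\end{equation}
where $\lambda_p$ is the radial Liouville form of a Darboux chart centred at $p$.

The flow of $H_i$ determines a lift $\tilde\phi_i$ to $\widetilde M$ which commutes with deck transformations. By (S1) it has a fixed point, which can be taken in a given compact fundamental domain. After extraction, $\tilde\phi_i$ therefore converges uniformly to a lift $\tilde\phi$ of $\phi$. The graph of $\tilde\phi$ defines a lift of $\Gamma$ to $\widehat N$, and so of a neighbourhood $U$ of $\Gamma$. In this way we regard $\lambda$ as a form on $U$, and we call $\rho_s$ its Liouville flow. For $i$ large, $\Gamma_i\subset U$ is a brane: it is the image of $(\Delta,0)$ under the flow of $H_i(y)$ in $\widehat N$.

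For $p\in\Fix\phi$, let $[p]\in\pi_1(M,p)$ be the class of a path from a lift $\tilde p$ to $\tilde\phi(\tilde p)$. Call $k\geq1$ \emph{admissible} if $\Fix\phi^k=\Fix\phi$, and $[p]^k\neq1$ whenever $[p]\neq1$. The integers $k$ of theorem \ref{thm:action} are admissible.

Identify a neighbourhood $W$ of $\Delta$ in $N$ with a neighbourhood of the zero section of $T^*M$, so that the fibres are tangent along $\Delta$ to $\{(v,-v)\}$. Put $h_i=\id\times\phi_i$, and take $W$ so small that $h_i(W)\subset U$ for $i$ large. On $W$, the form $h_i^*\lambda$ differs from the canonical one by an exact form. So $h_i$ identifies branes in $W\subset T^*M$ with branes in $h_i(W)$. We fix the additive constant by requiring that $O$ correspond to $\Gamma_i$. In this chart the Liouville flow becomes
$$
\Theta_s=h_i^{-1}\circ\rho_s\circ h_i ,
$$
whose dependence on $i$ is left implicit. For $|s|\leq\delta$, it moves $x$ by at most $C\delta$. If $i$ is large depending on $\delta$, it moves $y$ by at most $C\delta^\beta$.

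Finally, if $g:M\to\R$ is smooth and $\|dg\|$ is small, let $O_g$ be the image of $O$ under the time-$1$ flow of $g(x)$. The flow of $g(y)$ gives the same isotopy of branes, through the graphs of the flow of $g$.

\begin{theorem}[First order expansion]\label{thm:first-order}
There is $\eps>0$ such that, for $\delta>0$ small and $i$ large depending on $\delta$, there is a smooth function $g_{i,\delta}$ on $M$ with
\begin{itemize}
\item[(i)] $\|dg_{i,\delta}\|\leq\delta^{\frac12+\eps}$,
\item[(ii)] $d_\gamma(\Theta_\delta O,O_{g_{i,\delta}})\leq\delta^{1+\eps}$,
\item[(iii)] $\|g_{i,2\delta}-(1+e^\delta)g_{i,\delta}\|\leq\delta^{1+\eps}$.
\end{itemize}
\end{theorem}

\subsection{Proof of theorem \ref{thm:action}}

Besides theorem \ref{thm:first-order}, we use two claims, which are proved in section \ref{sec:claims}. In both of them $k$ is admissible and $a\neq0$.

\begin{claim}\label{cl:scaling}
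For $\delta$ small and $i$ large depending on $\delta$,
$$
\big|c\big(a,(H_i\#g_{i,\delta})^{\#k}\big)-e^\delta c(a,H_i^{\#k})\big|\leq k\delta^{1+\eps}.
$$
\end{claim}

\begin{claim}\label{cl:finite}
Let $u:M\to\R$ be smooth, and constant near each fixed point of $\phi$. After extracting a subsequence, there is a finite set $T\subset\R$ such that, for every small $\tau$, all accumulation points of the sequence $c\big(a,(H_i\#\tau u)^{\#k}\big)$ lie in $T+k\tau\,u(\Fix\phi)$.
\end{claim}

Put $\delta_j=2^{-j}$, $\tau_j=e^{\delta_j}-1$ and $S_{i,j}=g_{i,\delta_j}/\tau_j$. Since $c(H_i)=0$, claim \ref{cl:scaling} gives $|c(H_i\#g_{i,\delta})|\leq\delta^{1+\eps}$. By (S2), $c(H_i\#g_{i,\delta})$ lies between the extrema of $g_{i,\delta}$. Together with (i), this shows that for each large $j$ the functions $S_{i,j}$ are uniformly bounded and uniformly Lipschitz. After a diagonal extraction, they converge uniformly to a function $S_j$ as $i\to\infty$. As $\tau_{j-1}=(1+e^{\delta_j})\tau_j$, property (iii) gives $\|S_{j-1}-S_j\|\leq\delta_j^\eps$. So $S_j$ converges uniformly to a continuous function $S$.

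Fix an admissible $k$ and $a\neq0$, and put $c_\infty=\lim_ic(a,H_i^{\#k})$. Given $\eta>0$, choose a smooth function $u$, constant near each fixed point, with $\|u-S\|\leq\eta$. By claim \ref{cl:scaling} and (S2),
$$
\big|c\big(a,(H_i\#\tau_ju)^{\#k}\big)-(1+\tau_j)c(a,H_i^{\#k})\big|\leq k\delta_j^{1+\eps}+k\tau_j\|S_{i,j}-u\|.
$$
Let $i\to\infty$ along the subsequence of claim \ref{cl:finite}. For each large $j$, we obtain $t\in T$ and $p\in\Fix\phi$ with
$$
|t+k\tau_ju(p)-(1+\tau_j)c_\infty|\leq2k\eta\tau_j .
$$
One pair $(t,p)$ occurs for infinitely many $j$. For this pair we must have $t=c_\infty$, and then $|ku(p)-c_\infty|\leq2k\eta$. Thus $c_\infty$ is within $3k\eta$ of the finite set $kS(\Fix\phi)$. Since $\eta$ is arbitrary, it belongs to this set.\qed

\subsection{Proofs of claims \ref{cl:scaling} and \ref{cl:finite}}\label{sec:claims}

The Lagrangian $\rho_\delta\Gamma_i$ need not be a graph, so we describe iteration in Lagrangian terms. In $N^k$, with coordinates $(x_j,y_j)$ for $j\in\Z/k$, consider the Lagrangians $\Delta^k$ and
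$$
\Lambda=\{y_j=x_{j+1}\text{ for all }j\}.
$$
A path from $\Delta^k$ to $\Lambda$ unfolds into a loop in $M$, and a strip unfolds into a cylinder. We only consider paths whose loop is contractible. The pair $(\Delta^k,\Lambda)$ is weakly exact in the sense of \cite[Section 2]{HLS}, so a Hamiltonian $G$ on $N^k$ has a filtered Floer homology, with spectral numbers $c_\Lambda(a,G)$. Let $c_\Delta(G)$ be the spectral number of the fundamental class for the pair $(\Delta^k,\Delta^k)$. We need four standard facts.

\begin{itemize}
\item[(F1)] $c_\Lambda(a,G)$ is continuous in $G$ and lies in the action spectrum, which has measure zero \cite{HLS}. By linear interpolation, it therefore depends only on the isotopy of $\Delta^k$ and on the values of $G$ along it.

\item[(F2)] For $G=\sum_jH(y_j)$, unfolding identifies the filtered Floer homology with that of $H^{\#k}$, as in the case $k=1$ \cite{LZ}. This is how we label classes by $a\in H_*(M)$, and $c_\Lambda(a,G)=c(a,H^{\#k})$.

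\item[(F3)] $c_\Lambda(a,G\#G')\leq c_\Lambda(a,G)+c_\Delta(G')$. This is the triangle inequality of \cite[Section 2.5]{HLS} for the action of the unit.

\item[(F4)] If $G'$ is supported in a small disc bundle of $T^*M^k$ around $\Delta^k$, then $c_\Delta(G')=c_+(F)$, where $F$ generates the image of the zero section.
\end{itemize}

Let us justify (F4). The canonical form of the disc bundle extends to a Liouville form on $\widehat N^k$. Write the Floer and continuation trajectories as holomorphic strips with boundary in the disc bundle, for almost complex structures of contact type along its boundary. They lift to $\widehat N^k$, so they stay in the disc bundle by the integrated maximum principle \cite[Lemma 7.2]{AS}. Hence $c_\Delta(G')$ can be computed in $T^*M^k$, where it equals $c_+(F)$ by \cite{MO} (see also \cite{MVZ}).

\medskip

\noindent{\it Proof of claim \ref{cl:scaling}:}
Write $g=g_{i,\delta}$, and let $\Phi^t$ be the flow of $g(x)$. For $s\in[0,\delta]$, consider the following isotopy of branes, starting at $\Delta$. First follow $t\mapsto\Phi^{-t}\Theta_{ts}O$ for $t\in[0,1]$, then apply the flow of $g(x)$, and then the flow of $H_i(y)$. It ends at the brane $\rho_s\Gamma_i$. Let $c(s)$ be the number $c_\Lambda(a,\cdot)$ for the $k$-fold product of this isotopy. By (F1) and (F2), $c(0)=c(a,H_i^{\#k})$.

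Without the first stage, the spectral number would be $c\big(a,(H_i\#g)^{\#k}\big)$. The first stage is generated by a Hamiltonian supported near $\Delta^k$. Applying (F3) and (F4) to this Hamiltonian and to its inverse, we get
$$
\big|c(\delta)-c\big(a,(H_i\#g)^{\#k}\big)\big|\leq k\,d_\gamma(\Phi^{-1}\Theta_\delta O,O)\leq k\delta^{1+\eps}.
$$

It remains to see that $c(\delta)=e^\delta c(0)$. The set $\Gamma^k\cap\Lambda$ consists of the points $(p,\dots,p)$ with $p\in\Fix\phi$. For $\delta$ small and $i$ large, any point $(z_1,\dots,z_k)$ of $(\rho_s\Gamma_i)^k\cap\Lambda$ is close to one of them. Its loop represents $[p]^k$. As $k$ is admissible, this loop is contractible exactly when $[p]=1$, and in that case $\lambda$ has the form \eqref{eq:radial} near the points $z_j$.

The action of such a point is $\sum_jf(z_j)$, where $f$ is the primitive of the brane $\rho_s\Gamma_i$. Indeed, $f(z_j)$ is the integral of the Hamiltonian plus the integral of $\lambda$ along the $j$-th component of the chord. Extend this component by the radial segment from $z_j$ to $(p,p)$, on which $\lambda$ vanishes. The integral of $\lambda$ then equals minus the area of a disc spanning the corresponding loop in $M$. When these $k$ loops are concatenated, the radial segments cancel.

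Moreover, the radial field is tangent to $\Lambda$. So $\rho_s$ matches the contractible intersection points at time $0$ with those at time $s$, and multiplies their actions by $e^s$. The continuous function $e^{-s}c(s)$ thus takes values in a fixed finite set, and is constant.\qed

\medskip

\noindent{\it Proof of claim \ref{cl:finite}:}
Let $\mathcal C=\mathcal C_i$ be the Floer complex of $(\Gamma_i^k,\Lambda)$, defined by unperturbed holomorphic strips. We choose its regular almost complex structures in a small $C^0$-neighbourhood of a compatible one which is independent of $i$. Each generator is close to a point $(p,\dots,p)$, and we say that it \emph{belongs to} $p$.

\medskip\noindent{\bf Step I: the differential does not change.}
Let $v$ be a $C^2$-small function on $M$, constant on a fixed neighbourhood of each fixed point. The Hamiltonian field $X$ of $\sum_jv(x_j)$ vanishes near $\Gamma^k\cap\Lambda$. So there is a cutoff function $\chi$, independent of $v$ and equal to $1$ near $\Gamma^k$, such that $\chi X$ vanishes on $\Lambda$.

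The time-$1$ map of $\chi X$ fixes $\Lambda$. For $i$ large, it takes $\Gamma_i^k$ to the $k$-th power of the graph associated with $H_i\#v$. Being $C^1$-close to the identity, it takes our almost complex structures to tame ones. Hence the filtered Floer homology of $(H_i\#v)^{\#k}$ is computed by the same complex $\mathcal C$, in which the actions of the generators belonging to $p$ are shifted by $kv(p)$. The smallness required of $v$ does not depend on $i$.

The differential decreases each of these shifted filtrations. Since the values $v(p)$ can be chosen independently, there is $E>0$, independent of $i$, with the following property: any component of the differential between generators belonging to different points decreases the action by more than $2E$.

\medskip\noindent{\bf Step II: counting the possible values.}
The level of a chain is the largest action of its generators, and the level of a class is the least level of its representatives. Let $e\in H(\mathcal C)$ be non-zero, of level $l$. By step I, the complex
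$$
\mathcal D=\mathcal C^{\leq l+E}/\mathcal C^{\leq l-E}
$$
is a direct sum of subcomplexes $\mathcal D_p$, one for each fixed point.

Let $Z\subset H(\mathcal D)$ be the set of classes of those cycles which represent $e$ and have level at most $l+E/2$. Two such cycles differ by a boundary of $\mathcal C$. These differences span a subspace of $H(\mathcal C^{\leq l+E})$ whose dimension is at most the number of finite bars of $\phi_i^k$ of length at least $E/2$. This number is bounded in $i$, because the barcodes of $\phi_i^k$ converge up to shift. So the cardinality of $Z$ is bounded. Let $T_i(e)$ be the set of levels of the non-zero components $\zeta_p$ of the classes $\zeta\in Z$.

Now shift the filtration by $v=\tau u$, with $\tau$ small and $k|\tau|\|u\|\leq E/4$. The new level $l_\tau$ of $e$ satisfies $|l_\tau-l|\leq E/4$. A cycle realizing $l_\tau$ has old level at most $l+E/2$, so it defines a class $\zeta\in Z$. Put
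$$
l'=\max_{\zeta_p\neq0}\big(\text{level}(\zeta_p)+k\tau u(p)\big).
$$
Then $l'\leq l_\tau$. Conversely, adding a boundary to our cycle turns it into the sum of optimal representatives of the $\zeta_p$ and of a chain of old level at most $l-E$. So $l_\tau\leq\max(l',l-3E/4)$, which forces $l_\tau=l'$.

Hence all spectral invariants of $(H_i\#\tau u)^{\#k}$ lie in $T_i+k\tau\,u(\Fix\phi)$, where $T_i=\bigcup_eT_i(e)$. The sets $T_i$ do not depend on $\tau$, are uniformly bounded, and have bounded cardinality. A subsequence of them converges to a finite set $T$.\qed

\section{The Liouville flow to first order}\label{sec:liouville}

This section proves theorem \ref{thm:first-order}. Throughout, $\delta$ is small, and $i$ is large depending on $\delta$. The constants $C$ and $\eps>0$ do not depend on $\delta$ or $i$, and may change from line to line.

The idea is that a Lagrangian which is locally the graph of a map, and lies within $r$ of $\Delta$, is at spectral distance $O(r^2)$ from the graph of a differential. We therefore want $r\leq\delta^{1/2+\eps}$. For $\Theta_\delta O$ we only know that $r\leq C\delta^\beta$, so when $\beta\leq1/2$ we first change the Liouville form.

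\subsection{Changing the Liouville form}

Since $\alpha\leq\beta$ and \eqref{eq:H} holds, either $\beta>1/2$, or $0<\alpha\leq\beta\leq1/2$. In the second case we lower $\alpha$ slightly if necessary, so that $\alpha<1/2$. The next lemma trades motion in $y$, which is amplified by $\phi^{-1}$, for motion in $x$, which is not. Its function $K_0$ is a substitute for a primitive of $\lambda$ along $\Gamma$, in the spirit of the Lyons--Victoir extension of H\"older paths \cite{LV}.

\begin{lemma}\label{le:K}
Assume that $0<\alpha<1/2$, and let $C_1-1$ be the H\"older constant of $\phi$. There is an $\alpha$-H\"older function $K_0$ on $M$ with the following property. For every small $\ell>0$ there is a smooth function $K$ on $V_\ell=\{\dist(y,\phi(x))<C_1\ell^\alpha\}$ such that, with $C$ independent of $\ell$,
\begin{align}
|K(x,y)-K_0(x)|&\leq C\ell^\alpha,\label{eq:K1}\\
|(\lambda-dK)(\dot x,\dot y)|&\leq C\ell^{2\alpha-1}|\dot x|+C\ell^\alpha|\dot y|.\label{eq:K2}
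\end{align}
\end{lemma}

\noindent{\it Proof:}
Embed $M$ in a Euclidean space, mollify $\phi$ at scale $t$, and project back to $M$. This gives smooth maps $m_t:M\to M$, for $0<t\leq t_0$, with
$$
\dist(m_t,\phi)\leq Ct^\alpha,\qquad|dm_t|+|\partial_tm_t|\leq Ct^{\alpha-1}.
$$
For $(x,y)\in V_\ell$, let $\theta_{x,y}$ be the path which follows $m_t(x)$ as $t$ decreases from $t_0$ to $\ell$, and then the short geodesic from $m_\ell(x)$ to $y$. If $t_0$ is small, $\{x\}\times\theta_{x,y}$ lies in $U$. Let $K(x,y)$ be the integral of $\lambda$ along it.

By Stokes' formula, $(\lambda-dK)(\dot x,\dot y)$ is the sum of a term $O(|\dot x|)$, coming from the initial point of the path, and of $\pm\int\om(\theta',J)$, where $J$ is the variation of $\theta_{x,y}$. The first part of the path contributes at most
$$
C|\dot x|\int_\ell^{t_0}t^{2\alpha-2}\,dt\leq C\ell^{2\alpha-1}|\dot x|.
$$
The geodesic has length at most $C\ell^\alpha$, and along it $|J|\leq C(\ell^{\alpha-1}|\dot x|+|\dot y|)$. This proves \eqref{eq:K2}.

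For $0\leq r\leq t_0$, let $K_r(x)$ be the integral of $\lambda$ along $(x,m_t(x))$ as $t$ decreases from $t_0$ to $r$. Then $|K_r-K_0|\leq Cr^\alpha$, which gives \eqref{eq:K1}. The same Stokes computation gives $|dK_r|\leq Cr^{\alpha-1}$. Taking $r=\dist(x,x')$, we find $|K_0(x)-K_0(x')|\leq C\dist(x,x')^\alpha$.\qed

\medskip

When $\beta>1/2$ we simply put $K=K_0=0$.

We also need Liouville forms which are locally split. Cover $\Gamma$ by finitely many products $B_1\times B_2\Subset U$ of balls. For each of them, choose a compactly supported smooth function $K'$ on $U$ such that, on $B_1\times B_2$, the form $\lambda-dK'$ is the sum of a form in $x$ and a form in $y$. Its Liouville flow is a product there.

Given such a $K'$ and $\mu,\nu\in[0,1]$, apply to $\Gamma_i$ the time-$\delta$ Liouville flow of
$$
\lambda-\mu\,dK-\nu\,dK',
$$
and pull the result back by $h_i$. We call this brane $L(\mu,\nu)$. Thus $L(0,0)=\Theta_\delta O$, and $L(\mu,0)$ does not depend on $K'$. Put $\tau=e^\delta-1$.

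\begin{lemma}\label{le:family}
For a suitable $\ell=\ell(\delta)$, these branes are well defined and have the following properties.
\begin{itemize}
\item[(i)] The map from $\Delta$ to $L(\mu,\nu)$ given by the flow moves points by at most $\delta^\eps$. For $L(1,0)$, it moves them by at most $\delta^{1/2+\eps}$.
\item[(ii)] At a point $(x,y)\in L(\mu,\nu)$, the isotopies obtained by varying $\mu$ and $\nu$ have the respective Hamiltonians
$$
-\tau K_0(x)+O(\delta^{1+\eps})\qquad\text{and}\qquad-\tau K'(x,\phi_i(y))+O(\delta^{1+\eps}).
$$
\end{itemize}
\end{lemma}

\noindent{\it Proof:}
(i) If $\beta>1/2$, the trajectories in $U$ have length at most $C\delta$. After $h_i^{-1}$ is applied, points have moved by at most $C\delta^\beta$.

Consider the other case. By \eqref{eq:K2}, all our Liouville fields have $x$-component at most $C_2\ell^{2\alpha-1}$ and bounded $y$-component on $V_\ell$, with $C_2$ independent of $\ell$. Define $\ell$ by
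$$
\ell^{2-2\alpha}=C_2\delta.
$$
As long as a trajectory issued from $\Gamma_i$ stays in $V_\ell$, and up to time $\delta$, it moves $x$ by at most $\ell$ and $y$ by at most $C\delta$. Along it we then have
$$
\dist(y,\phi(x))\leq(C_1-1)\ell^\alpha+C\delta+\dist(\phi_i,\phi)<C_1\ell^\alpha,
$$
so it does stay in $V_\ell$. After $h_i^{-1}$ is applied, points have moved by at most $C(\ell+\delta^\beta)$.

For $(\mu,\nu)=(1,0)$, the $y$-component of the field is at most $C\ell^\alpha$. The bound then improves to
$$
C\big(\ell+(\delta\ell^\alpha)^\beta\big)\leq C\Big(\delta^{\frac1{2-2\alpha}}+\delta^{\frac{\beta(2-\alpha)}{2-2\alpha}}\Big).
$$
The first exponent exceeds $1/2$ because $\alpha>0$. The second one exceeds $1/2$ if and only if $\beta(2-\alpha)>1-\alpha$, which is \eqref{eq:H}.

(ii) Write $P=\mu K+\nu K'$, and let $(j,f)$ be the $\lambda$-brane in $U$ reached at time $s$. Its Hamiltonian in the direction $s$ is $G=f-P\circ j$. Let $G'$ be its Hamiltonian in the direction $\mu$. From the definitions,
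\begin{align*}
\partial_sG'-\partial_\mu G&=-d\lambda(\partial_sj,\partial_\mu j)=-(\lambda-dP)(\partial_\mu j),\\
\partial_\mu G&=G'+(\lambda-dP)(\partial_\mu j)-K\circ j.
\end{align*}
So $\partial_sG'=G'-K\circ j$. As $G'$ vanishes at $s=0$, its value at $s=\delta$ is
$$
-\int_0^\delta e^{\delta-s}K\circ j_s\,ds.
$$
The same formula holds for $\nu$, with $K'$ in place of $K$. The trajectories have length at most $\delta^\eps$. The result follows from \eqref{eq:K1}, since $K_0$ is H\"older and $K'$ is Lipschitz.\qed

\subsection{The fibres of the generating function}

We now show that the fibres of the generating function of $L(1,0)$ have small boundary depth. The proof pairs the brane with its dual. It is related to the use of $\phi\times\phi^{-1}$ in \cite{BHS2}.

\begin{lemma}\label{le:fibre}
If $F$ generates $L(1,0)$, then $b(F_{w_0})\leq\delta^{1+\eps}$ for every $w_0\in M$.
\end{lemma}

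\noindent{\it Proof:}
Choose $K'$ so that $(w_0,\phi(w_0))$ lies in the corresponding product $B_1\times B_2$, at a definite distance from its boundary. Take a Darboux chart centred at $w_0$, obtained by translation from a fixed finite atlas. By compactness, all the constants below are uniform in $w_0$.

\medskip\noindent{\bf Step I: a test function.}
In $W\times W$, with the form $\Omega\oplus(-\Omega)$, consider the germ at the origin of the Lagrangian
$$
\mathcal T=\{((x,y),(x',y'))\;|\;y'=y,\ x'=-x\}.
$$
It is transverse to the zero section $\{x=y,\ x'=y'\}$, and to the cotangent fibre, whose tangent space is $\{x=-y,\ x'=-y'\}$. In cotangent coordinates $(w,p),(w',p')$, it therefore has an equation
$$
(p,-p')=-dq(w,w'),
$$
where $q$ has a non-degenerate critical point at $0$. Extend the germ $q$ to $\R^{4n}$, so that it is a non-degenerate quadratic form outside a compact set and $|(w,w')|\leq C|dq(w,w')|$ everywhere.

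Let $\kappa:\R^{2n}\to M$ be a smooth map with bounded differential, equal to the chart near $0$. For a generating function $F$ of a brane $L=L(\mu,\nu)$, and for $s\in[0,1]$, put
$$
\mathcal F_s^L(w,w',\xi,\xi')=F(\kappa(sw),\xi)-F(\kappa(sw'),\xi')+q(w,w').
$$
This function on a vector space is quadratic at infinity. If $L\subset\{|p|\leq r\}$, its critical points satisfy $|dq|\leq Cr$, hence
\begin{equation}\label{eq:crit}
|(w,w')|\leq Cr.
\end{equation}
By lemma \ref{le:family} (i), we can take $r=\delta^\eps$. So the critical points of $\mathcal F^L_1$ correspond to points of $(L\times L)\cap\mathcal T$ within $C\delta^\eps$ of the origin.

\medskip\noindent{\bf Step II: moving the brane.}
Near the origin, $L(0,1)$ is obtained from a graph by product maps, so it projects injectively to the second factor. A point of $(L\times L)\cap\mathcal T$ then has $x=x'=0$. There is at most one such point, since $L(0,1)$ also projects injectively to the first factor there. Hence $b(\mathcal F_1^{L(0,1)})=0$.

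Now move $(\mu,\nu)$ along the segment from $(0,1)$ to $(1,0)$. At a critical point, the derivative of $\mathcal F^L_1$ is the difference between the values of the Hamiltonian of this isotopy at two points $(x,y)$ and $(x',y)$. These points have the same second coordinate, and $|x-x'|\leq C\delta^\eps$. By lemma \ref{le:family} (ii), the difference is at most $\delta^{1+\eps}$. Lemma \ref{le:stability} gives
$$
b(\mathcal F_1^{L(1,0)})\leq\delta^{1+\eps}.
$$

\noindent{\bf Step III: separating the variables.}
Take $L=L(1,0)$, for which $r=\delta^{1/2+\eps}$. By \eqref{eq:crit}, $|\partial_s\mathcal F^L_s|\leq Cr^2$ at the critical points. Lemma \ref{le:stability} now gives $b(\mathcal F_0^L)\leq\delta^{1+\eps}$. But $\mathcal F^L_0$ is the direct sum of $F_{w_0}$, $-F_{w_0}$ and $q$, so $b(F_{w_0})\leq b(\mathcal F^L_0)$.\qed

\subsection{Proof of theorem \ref{thm:first-order}}

\noindent{\bf Proof of (i) and (ii):}
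Let $F^\mu$ generate $L(\mu,0)$. Lemma \ref{le:stability}, applied along paths in $M$, shows that $w\mapsto\sigma(F^1_w)$ is $\delta^{1/2+\eps}$-Lipschitz. Let $g=g_{i,\delta}$ be the mollification at scale $\sqrt\delta$ of
$$
g_0(w)=\sigma(F^1_w)+\tau K_0(w).
$$
Since $K_0$ is H\"older, $\|dg\|\leq\delta^{1/2+\eps}$ and $\|g-g_0\|\leq\delta^{1+\eps}$. This gives (i).

By lemma \ref{le:family}, $\partial_\mu F^\mu_w=-\tau K_0(w)+O(\delta^{1+\eps})$ at the critical points of $F_w^\mu$. Applying lemma \ref{le:stability} to $F^\mu_w+\mu\tau K_0(w)$, and using lemma \ref{le:fibre}, we get
$$
b(F^0_w)\leq\delta^{1+\eps},\qquad|\sigma(F^0_w)-g(w)|\leq\delta^{1+\eps}\qquad\text{for all }w\in M.
$$
Lemma \ref{le:local-global} for $F^0-g$ then gives $d_\gamma(\Theta_\delta O,\gr dg)\leq\delta^{1+\eps}$.

To deduce (ii), note that for any smooth $u$ with $\|du\|$ small,
\begin{equation}\label{eq:graph}
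d_\gamma(O_u,\gr du)\leq C\|du\|^2.
\end{equation}
Indeed, the isotopy $O_{tu}$ stays within $C\|du\|$ of the zero section. Its Hamiltonian $u(x)$ thus differs from $u(w)$ by at most $C\|du\|^2$. If $F_t$ generates $O_{tu}$, lemma \ref{le:stability} applied to $F_t-tu$ gives \eqref{eq:graph}.

\medskip\noindent{\bf Proof of (iii):}
We use $\Theta_{2\delta}=\Theta_\delta\circ\Theta_\delta$. First,
\begin{equation}\label{eq:conformal}
d_\gamma(\Theta_{2\delta}O,\Theta_\delta O_g)=e^\delta d_\gamma(\Theta_\delta O,O_g).
\end{equation}
To see this, apply $\Theta_s$ to the two branes on the right. The corresponding numbers $c_\pm$ are continuous in $s$, and are differences of primitives at intersection points. So $e^{-s}c_\pm$ stays in a fixed set of measure zero, and is constant.

Next, let $\Phi^t$ be the flow of $g(x)$, and consider the isotopy
$$
t\mapsto\Phi^{e^\delta(1-t)}\,\Theta_\delta\,\Phi^t\,O,\qquad t\in[0,1],
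$$
from $\Phi^{e^\delta}\Theta_\delta O$ to $\Theta_\delta O_g$. At the image of a point $z\in\Phi^tO$, its Hamiltonian is $e^\delta(g(x)-g(x'))$, where $x$ and $x'$ are the first coordinates of $z$ and $\Theta_\delta z$. As $\dist(x,x')\leq C\delta$, lemma \ref{le:stability} gives
\begin{equation}\label{eq:commute}
d_\gamma(\Theta_\delta O_g,\Phi^{e^\delta}\Theta_\delta O)\leq C\delta\|dg\|.
\end{equation}
Finally, by Hamiltonian invariance,
\begin{equation}\label{eq:last}
d_\gamma(\Phi^{e^\delta}\Theta_\delta O,O_{(1+e^\delta)g})=d_\gamma(\Theta_\delta O,O_g).
\end{equation}
Add \eqref{eq:conformal}, \eqref{eq:commute} and \eqref{eq:last}, and use (i) and (ii) for $\delta$ and $2\delta$. We obtain
$$
d_\gamma(O_{g_{i,2\delta}},O_{(1+e^\delta)g})\leq\delta^{1+\eps}.
$$
By \eqref{eq:graph} and (i), the same bound holds for the graphs of the differentials of these two functions, whose spectral distance is $\|g_{i,2\delta}-(1+e^\delta)g\|$.\qed

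\appendix
\section{Lemmata on functions quadratic at infinity}\label{sec:app}

The first lemma is classical. The second one is a form of Viterbo's inverse reduction inequality \cite{Vi2}. We prove both in the form that we need.

\begin{lemma}\label{le:stability}
Let $F_s:B\times\R^m\to\R$, $s\in[0,1]$, be a smooth family, such that $F_s-Q$ has uniformly bounded differential and $\partial_sF_s$ grows at most linearly. If $|\partial_sF_s|\leq\eta$ at the critical points of $F_s$, then
$$
|c_\pm(F_1)-c_\pm(F_0)|\leq\eta,\qquad|b(F_1)-b(F_0)|\leq2\eta.
$$
\end{lemma}

\noindent{\it Proof:}
Fix $\eta'>\eta$. Choose a smooth family of functions $\chi_s$ with values in $[0,1]$, which vanish near the critical points of $F_s$ and equal $1$ where $|\partial_sF_s|\geq\eta'$. The vector field
$$
-\chi_s\,(\partial_sF_s)\,\nabla F_s/|\nabla F_s|^2
$$
is bounded. Along its flow, $F_s$ varies with speed at most $\eta'$. Its time-$1$ map $\psi$ therefore satisfies $\|F_1\circ\psi-F_0\|\leq\eta'$. The estimates follow by comparing sublevel sets and letting $\eta'\to\eta$.\qed

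\begin{lemma}\label{le:local-global}
Let $F:B\times\R^m\to\R$ be such that $F-Q$ is constant outside a compact set, and let $\eta>0$. If $b(F_w)\leq\eta$ and $|\sigma(F_w)|\leq\eta$ for all $w\in B$, then $|c_\pm(F)|\leq(4\dim B+2)\eta$.
\end{lemma}

\noindent{\it Proof:}
Put $d=\dim B$. For an open set $V\subset B$, write $H^t_V=H^t(F_{|V\times\R^m})$. Call $V$ \emph{small} if there is $w_0$ with $\|F_w-F_{w_0}\|<\eta$ for all $w\in V$. In that case, the map $H^t_V\to H^{t+4\eta}_V$ factors through
$$
H_*(V)\otimes H^{t+\eta}(F_{w_0})\to H_*(V)\otimes H^{t+3\eta}(F_{w_0}).
$$
It therefore vanishes for $t<-2\eta$. The same holds for a disjoint union of small open sets.

Using a fine triangulation, cover $B$ by open sets $V_0,\dots,V_d$, each of which is such a disjoint union. We claim that for every open $V\subset V_0\cup\dots\cup V_j$, the map $H^t_V\to H_V^{t+4(j+1)\eta}$ vanishes when $t<-(4j+2)\eta$. The case $j=0$ has just been treated.

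For the inductive step, put $V'=V\cap(V_0\cup\dots\cup V_{j-1})$ and $V''=V\cap V_j$. The Mayer--Vietoris boundary of a class of $H^t_V$ lies in $H^t_{V'\cap V''}$, so it vanishes at level $t+4\eta$. At that level, the class is therefore the sum of a class from $V'$ and a class from $V''$. Both vanish after a further increase of $4j\eta$, which proves the claim.

Taking $V=B$, we get $c_-(F)\geq-(4d+2)\eta$. The same argument for $-F$ gives $c_+(F)\leq(4d+2)\eta$.\qed

\end{document}
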